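\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}

\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\ND{\operatorname{ND}}

\title{Expansivity of shift automorphisms is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37B10; Secondary: 37B05, 37B15, 03D35, 20F10}
\keywords{expansivity, nonexpansive half-spaces, cellular automata, automaton groups}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a reversible one-dimensional cellular automaton is expansive. This holds for the automorphisms of any fixed infinite irreducible shift of finite type. More precisely, automorphisms of finite order cannot be told apart from those whose nonexpansive half-planes fill all but an arbitrarily small part of the circle of directions. A one-sided version of the construction shows that the finiteness problem for automaton groups is undecidable.
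\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism of a compact metric space is \emph{expansive} if, for some $\epsilon>0$, no two different points stay $\epsilon$-close under all its iterates. By a theorem of S.~Schwartzman \cite{Sch}, on an infinite space neither the positive nor the negative iterates are enough to separate points in this way.

M.~Boyle and D.~Lind \cite{BL} found the counterpart of this fact for $\Z^d$-actions. Call a unit vector $v$ \emph{nondeterministic}, and the half-space $\{z:\langle z,v\rangle<0\}$ \emph{nonexpansive}, if for every $\epsilon>0$ two different points stay $\epsilon$-close along this half-space. Every infinite system has such a vector. S.~Donoso, A.~Maass and S.~Petite \cite{DMP} proved the stronger statement that the origin lies in the convex hull of the nondeterministic vectors (see also \cite{BDP}). In the opposite direction, every nonempty closed set of lines is the set of nonexpansive lines of some $\Z^2$-action \cite{BL,Hochman}, and C.~Zinoviadis \cite{Z} treated the case of two-dimensional shifts of finite type.

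These realizations live on spaces built for the purpose. The classical examples of the theory are more concrete. One takes a full shift, or an irreducible shift of finite type $(X,\sigma)$, together with an automorphism $\phi$, that is, a reversible cellular automaton. We write $\ND(\phi)$ for the set of nondeterministic vectors of the action $(n,m)\mapsto\sigma^n\phi^m$. The first thing one wants to know about this action is whether a given element is expansive. When it is, a finite search confirms it, and M.~Nasu's textile systems \cite{Nasu} can be used to study its dynamics. Whether expansivity can be \emph{decided} is a long-standing question; see \cite{Kari,KL}, and \cite{Boyle} for the surrounding problems. We answer it.

\begin{theo}\label{thm:main}
Let $X$ be an infinite irreducible shift of finite type, for instance $\{0,1\}^\Z$. There is no algorithm which, given block codes for an automorphism of $X$ and for its inverse, decides whether this automorphism is expansive.
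\end{theo}

The closest earlier results concern reversible cellular automata as well. J.~Kari and V.~Lukkarila \cite{KL} proved that left expansivity, a condition on only one of the two half-planes bounded by the time axis, is undecidable. Kari and N.~Ollinger \cite{KO} proved that having finite order is undecidable, and J.~Kopra \cite{Kopra} showed that Lyapunov exponents are uncomputable. We obtain Theorem~\ref{thm:main} from a dichotomy that controls both half-planes at once.

\begin{theo}\label{thm:gap}
Let $X$ be an infinite irreducible shift of finite type. From a Turing machine $M$ one can compute an automorphism $\phi_M$ of $X$, and its inverse, with the following properties.
\begin{enumerate}
\item If $M$ halts, then $\phi_M$ has finite order.
\item If $M$ does not halt, then $\ND(\phi_M)$ contains every unit vector $(v_1,v_2)$ with $|v_2|\le |v_1|$.
\end{enumerate}
\end{theo}

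In the first case $\ND(\phi_M)$ consists of two opposite vectors, the least that the theorem of \cite{DMP} allows. In the second case a power of $\phi_M$ has nearly the whole circle as its set of nondeterministic vectors. So this set cannot be approximated by an algorithm, however coarsely.

The proof uses a hierarchy of automata, each simulating the next one, in the manner of P.~G\'acs \cite{Gacs} and of B.~Durand, A.~Romashchenko and A.~Shen \cite{DRS}. M.~Hochman \cite{Hochman}, and then P.~Guillon and Zinoviadis (see \cite{Z}), used reversible hierarchies to prescribe nonexpansive directions. In their constructions the badly formed configurations are left out of the space. We cannot do this, since $X$ is given, and an automorphism cannot erase errors either. We therefore build a simulation that is exact on \emph{all} configurations: at every level, the automaton either performs a correct step of the next level or acts as a permanent wall. The simulation also loses almost no speed. If the hierarchy stops, information can only travel a bounded distance. If it goes on forever, information travels arbitrarily far at a definite speed.

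If one gives up the control on the speed, all the information can be made to flow in one direction. This has a consequence in group theory.

\begin{theo}\label{thm:onesided}
It is undecidable whether a given automorphism of a one-sided full shift has finite order, the alphabet being part of the input. It is also undecidable whether a given invertible Mealy automaton generates a finite group.
\end{theo}

The second problem was posed by R.~Grigorchuk, V.~Nekrashevych and V.~Sushchanskii \cite{GNS}, and we know of no earlier solution. P.~Gillibert settled its analogue for semigroups \cite{Gil1}, and the order of a single element of an automaton group is uncomputable \cite{Gil2,BM}. The link between the two statements of Theorem~\ref{thm:onesided} is due to M.~Delacourt and Ollinger \cite{DO}.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes the notation and collects some lemmas on reversible circuits. Section~\ref{sec:simulation} constructs the hierarchy and establishes its two possible behaviours. Theorems~\ref{thm:main} and \ref{thm:gap} are deduced in Section~\ref{sec:expansivity}, and Theorem~\ref{thm:onesided} in Section~\ref{sec:onesided}.

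\section{Preliminaries}\label{sec:prelim}

\subsection{Automorphisms and half-planes}
Let $\phi$ be an automorphism of a subshift $(X,\sigma)$. For $x,y\in X$ put
\[
\Delta(x,y)=\{(n,m)\in\Z^2:(\phi^mx)_n\ne(\phi^my)_n\}.
\]
Moving the pair by the action translates this set. Hence $v\in\ND(\phi)$ if and only if there are $x\neq y$ such that $\Delta(x,y)$ misses $\{z:\langle z,v\rangle<0\}$. In that case $\sigma^n\phi^m$ is not expansive for any $(n,m)$ orthogonal to $v$, since $\Delta(x,y)$ can be translated arbitrarily far from the line spanned by $(n,m)$.

Turing machines are started on the empty input unless another input is specified.

\subsection{Gates and diagrams}
A \emph{gate} over a finite set $A$ is an involution $g$ of $A\times A$. The elements of an interval $I\subseteq\Z$ are called \emph{wires}, and the pairs $(i,i+1)$ contained in $I$ are its \emph{bonds}. Given a \emph{parity} $p\in\{0,1\}$, the bond $(i,i+1)$ is \emph{active} at time $t$ if $t\equiv i+p \pmod 2$. A \emph{$g$-diagram} on $I$ is an array $(x_i^t)_{i\in I,\,t\in\Z}$ of elements of $A$, with a choice of parity, such that
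\[
(x_i^{t+1},x_{i+1}^{t+1})=g(x_i^t,x_{i+1}^t)\quad\text{whenever $(i,i+1)$ is active at time $t$.}
\]
Nothing is required of an end wire of $I$ when its bond is inactive. It may receive any value from outside.

\begin{defi}
An integer $R\ge1$ \emph{screens $g$ from the right} if the following holds for all $g$-diagrams $x,y$ on $[0,R]$ with the same parity and with $x^0=y^0$, and for all $t\ge0$. If $x_0^s=y_0^s$ for $0\le s\le t$ and the bond $(0,1)$ is active at time $t$, then $x_0^{t+1}=y_0^{t+1}$. Screening from the left is defined symmetrically, on $[-R,0]$.
\end{defi}

In words, the first discrepancy at wire $0$ cannot come from the right, whatever is fed into wire $R$.

\begin{lem}\label{lem:reversal}
Place one item on each of $Q$ consecutive wires. At each step swap the items across all active bonds, leaving any other item in place. Then every item moves at unit speed, waits one step at an end, and turns back. After $Q$ steps the order of the items is reversed.
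\end{lem}

\begin{proof}
Number the wires $0,\dots,Q-1$. Give the item on wire $i$ at time $t$ the label $i$ if $t\equiv i+p\pmod 2$, and the label $2Q-1-i$ otherwise. Each step adds $1$ to the label modulo $2Q$. Adding $Q$ to the label takes wire $i$ to wire $Q-1-i$.
\end{proof}

\subsection{Computing with uninitialized bits}
Arithmetic on bits is modulo $2$, and $[P]$ is $1$ if the statement $P$ holds and $0$ otherwise. An \emph{instruction} is an operation $z\leftarrow z+\psi(z_1,\dots,z_\nu)$, where the \emph{target} $z$ is not among the \emph{sources} $z_j$. It is an involution, so a list of instructions is undone by running it backwards. The next three lemmas combine Bennett's uncomputation \cite{Bennett} with the use of registers of unknown content, as in \cite{BC,Barenco}.

\begin{lem}\label{lem:test}
Let $w_1,\dots,w_m,d_1,\dots,d_m,b$ be distinct bits. There is a list $Z$ of $O(m)$ instructions, with at most two sources each, which adds $[w_1=\dots=w_m=0]$ to $b$ and restores all the other bits.
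\end{lem}

\begin{proof}
Let $L$ be the list $d_i\leftarrow d_i+d_{i-1}(1+w_i)$, for $i=2,\dots,m$. Run $L$, then $b\leftarrow b+d_m$, then $L$ backwards, then $d_1\leftarrow d_1+1+w_1$. Do all of this twice. The quantity added to $b$ in one pass is an affine function of $d_1$ with coefficient $\prod_{i\ge2}(1+w_i)$. The values of $d_1$ in the two passes differ by $1+w_1$, so the total added is $\prod_{i\ge1}(1+w_i)$.
\end{proof}

We call $b$ the \emph{flag} and $d_i$ the \emph{helper} of $w_i$.

Fix once and for all a universal Turing machine with polynomial overhead, working on a one-sided tape, which leaves its output bit in the first cell and stays still after halting. Write it as a local rule $u\colon\Sigma^3\to\Sigma$ with $\Sigma=\{0,1\}^h$, and put $r=3h$.

A \emph{tableau of size $\tau$} is a $\tau\times\tau$ array of elements of $\Sigma$. To \emph{fill} it, add to its first row the initial configuration of the universal machine, and then, row after row, add to each entry the image under $u$ of the three neighbouring entries of the previous row. Entries outside the array are read as blanks. Each symbol of the initial configuration is either a constant or a function of one \emph{input bit} stored elsewhere. Filling takes $O(\tau^2)$ instructions with at most $r$ sources each. Suppose that the tableau was zero and that the computation fits in it. Then a fixed bit of the last row, the \emph{answer}, equals the output of the machine.

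\begin{lem}[Guarded update]\label{lem:guard}
Let $f$ be a Boolean function of the input bits whose computation fits in a tableau, and let $W$ be a set of bits containing this tableau. Suppose that the input bits, the bits of $W$, their helpers, a flag $b$ and a bit $z$ are all distinct. There is a list of $O(|W|)$ instructions which adds $[W=0]f$ to $z$ and restores all the other bits.
\end{lem}

\begin{proof}
Let $P$ be the list that fills the tableau, adds to $z$ the product of $b$ and the answer, and undoes the filling. Its only effect is to add $b\tilde f$ to $z$, where $\tilde f$ depends on the input bits and on the initial content of the tableau. Moreover, $\tilde f=f$ when $W=0$. With $Z$ from Lemma~\ref{lem:test}, run $P,Z,P,Z$. This restores $b$ and adds $b\tilde f+(b+[W=0])\tilde f=[W=0]f$ to $z$.
\end{proof}

We now turn instructions into gates. Let $\Gamma=\{0,1\}^{1+r}$. An element of $\Gamma$ is a \emph{payload}, made of one \emph{data bit} and $r$ \emph{carriers}. The \emph{elementary gates} over $\Gamma$ are the swap, the \emph{left additions} $(y,y')\mapsto(y+\psi(y'),y')$ and the \emph{right additions} $(y,y')\mapsto(y,y'+\psi(y))$, where $\psi\colon\Gamma\to\Gamma$ is arbitrary. The identity is among them.

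\begin{lem}\label{lem:routing}
Consider a row of $w$ payloads and an instruction with at most $r$ sources. Suppose that its target and sources are the data bits of pairwise nonadjacent wires, and that the target is not on the last wire. Then the instruction is a composition of $O(w)$ additions across bonds. If all the sources lie to the right of the target, only left additions are used.
\end{lem}

\begin{proof}
A Boolean function of at most $r$ variables is a sum of at most $2^r$ monomials, so it suffices to treat $z\leftarrow z+z_1\cdots z_\nu$. Call the right neighbour of the target the \emph{hub}. The $j$-th \emph{cascade} follows the path from the wire of $z_j$ to the hub. It first adds $z_j$ to the $j$-th carrier of the next wire, and then adds this carrier to the $j$-th carrier of the following wire, and so on until the hub is reached.

For $J\subseteq\{1,\dots,\nu\}$, run all the cascades, omitting the first addition of the $j$-th one when $j\notin J$. The $j$-th carrier of the hub is then $c_j+[j\in J]z_j$, where $c_j$ does not depend on $J$. Add the product of these $\nu$ carriers to $z$, and undo the cascades. Doing this for every $J$ adds to $z$ the quantity $\prod_j\bigl(c_j+(c_j+z_j)\bigr)=z_1\cdots z_\nu$, and changes nothing else.
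\end{proof}

\section{The simulation theorem}\label{sec:simulation}

In this section we fix a Turing machine $M$ and construct gates $g_k$ such that $g_k$ simulates $g_{k+1}$. We then show that these gates are screened if $M$ halts, and that they carry signals at a definite speed otherwise.

\subsection{Gates with a schedule}
For $k\ge2$ put
\[
T=T_k=2^{6k},\qquad Q=Q_k=2^{6k}-2^{5k}.
\]
An element of the alphabet $A_k$ is a triple $(y,c,a)$ formed by a payload $y\in\Gamma$, a \emph{clock} $c\in\Z/2T\Z$ and an \emph{address} $a\in\{0,\dots,2T-1\}$. We write it in this order, most significant digits first, as a word of $n_k=12k+3+r$ bits. Let $\iota_a$ be the involution of $\Z/2T\Z$ that sends $c$ to $c+1$ if $c\equiv a\pmod2$, and to $c-1$ otherwise.

A \emph{schedule} assigns an elementary gate $\gamma(a,s)$ to each $a\in\Z/2Q\Z$ and each \emph{slot} $s\in\Z/2T\Z$ of the same parity as $a$. A bond whose wires hold $(y,c,a)$ and $(y',c',a')$ is \emph{correct} if
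\[
a,a'<2Q,\qquad a'\equiv a+1\pmod{2Q},\qquad c=c'.
\]
The \emph{gate of the schedule} keeps both addresses and replaces the clocks by $\iota_a(c)$ and $\iota_{a'-1}(c')$. On a correct bond it applies $\gamma(a,s)$ to $(y,y')$, where $\{c,\iota_a(c)\}=\{s,s+1\}$. On an incorrect bond it keeps the payloads. It preserves correctness and the slot $s$, so it is an involution. A bond is \emph{idle} during a step if it is inactive, if it is incorrect, or if its scheduled gate is the identity.

\begin{lem}\label{lem:control}
In a diagram for the gate of a schedule, the following hold for the wires other than the end wires.
\begin{enumerate}
\item The address of a wire is constant, and its clock evolves independently of all payloads and of the other wires.
\item A bond which is correct at one time is correct at all times.
\item On an interval whose bonds are all correct, the common clock either increases by one at every step or decreases by one at every step. The step between the clock values $s$ and $s+1$ applies the gates of slot $s$.
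\end{enumerate}
\end{lem}

\begin{proof}
A wire with address $a$ applies $\iota_a$ to its clock when its right bond is active, and $\iota_{a-1}$ when its left bond is active. This gives (1). These two involutions alternate, so the clock always moves in the same direction. Two neighbours whose addresses have opposite parities apply the same involution at each step. This gives (2) and (3).
\end{proof}

An interval as in (3) is called \emph{correct}. In it, a \emph{block} is a set of $Q$ consecutive wires with addresses $0,\dots,Q-1$ or $Q,\dots,2Q-1$. A \emph{checkpoint} is a time at which the clock is $0$ or $T$, and a \emph{period} runs from one checkpoint to the next. During the slots $0,\dots,T-1$, a block of the first kind is \emph{paired} with the block on its right. During the other slots it is paired with the block on its left. At a checkpoint with clock $c$, the \emph{content} of a block is the word of its $Q$ payloads, read starting from the end that faces its partner for the slots $c,\dots,c+T-1$.

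\subsection{The construction}
We first observe that, for any schedule, the gate over $A_k$ is a composition of $O(k)$ \emph{updates}
\begin{equation}\label{eq:updates}
z_i\leftarrow z_i+f_{k,i},\qquad i=1,2,\dots,
\end{equation}
where $z_i$ is one of the $2n_k$ bits and $f_{k,i}$ is a function of the current values of the others. Indeed, every elementary gate is a left addition followed by a right addition and another left addition. We perform these three rounds bit by bit, the choice of the additions being a function of the addresses and clocks. Then we update the digits of each clock, from the most significant to the least significant. The change of a digit depends only on the lower digits and on the address. The sequence of targets $z_i$ does not depend on the schedule. The identity of $A_k\times A_k$ has the same form, with all $f_{k,i}=0$.

\medskip
\noindent\emph{Layout.} Number the positions of a content $0,\dots,Q-1$. We name the data bits at the odd positions, in order, as follows. For each of the $n_{k+1}$ bits of a letter of $A_{k+1}$ there is a segment. It consists of a \emph{register bit}, a flag, and the bits of a tableau of size $2^k$, last row first, each preceded by its helper. This uses the first $O(k4^k)$ positions. The register bits form a letter of $A_{k+1}$, the \emph{register} of the block. A block is \emph{clean} if all its tableau bits are zero. No condition is put on the remaining bits.

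\medskip
\noindent\emph{Schedule.} Let $e$ be an arbitrary word, to be regarded as a program. We describe the slots $0,\dots,T-1$ on the pair of blocks with addresses $0,\dots,2Q-1$, and we set $\gamma(a,s)=\gamma(a-Q,s-T)$ for the other slots. Every gate that is not mentioned is the identity. In particular, this is the case on the bonds between different pairs.

The first $2^{5k}$ slots are used to compute. Let $\xi$ denote the $2n_{k+1}$ bits of the left and right registers. For each update $i$ in \eqref{eq:updates} at level $k+1$, in order, we run the list of Lemma~\ref{lem:guard} with the following data.
\begin{itemize}
\item The target is the register bit $z_i$. The flag and the tableau are those of its segment.
\item The tableau runs the program $e$ on the input $(e,M,k+1,i,\xi)$, with the bit $z_i$ of $\xi$ replaced by $0$.
\item The set $W$ consists of all the tableau bits of both blocks, listed from right to left.
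\end{itemize}
Lemma~\ref{lem:routing} turns these instructions into a sequence of additions. The $j$-th one is placed in slot $2j$ or $2j+1$, according to the parity of its bond. There are $O(k^24^k)$ instructions, all within distance $O(k4^k)$ of the central bond. They take $O(k^316^k)$ slots, which is less than $2^{5k}$ for large $k$.

In the last $Q$ slots, the gates on all the bonds inside each block are swaps.

If the layout, the initial row of a tableau or the sequence of additions does not fit in the allotted room, we use the trivial schedule instead. Finally, we define $g_k$ to be the identity if $M$ halts within $k$ steps, and the gate of this schedule otherwise.

\medskip
\noindent\emph{Choice of the program.} We claim that the map
\begin{equation}\label{eq:program}
(e,M,k,i,\xi)\longmapsto f_{k,i}(\xi),
\end{equation}
which gives the updates of $g_k$, is computable in time polynomial in $|e|+|M|+k$. One has to run $M$ for $k$ steps and to find a single value $\gamma(a,s)$. Pad with trivial operations so that all updates have the same number of instructions, all instructions the same number of cascades, and all cascades the same length. The additions are then generated by nested loops of bounded depth. The loop counters are recovered from $s$ by comparisons and divisions. The gate and its location are obtained from the counters by arithmetic on numbers with $O(k)$ digits, and by looking up one symbol of an initial row. This proves the claim. Note that $e$ is only copied in this procedure, and is never run.

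From now on, $e$ is a fixed program computing \eqref{eq:program} in polynomial time. Its running time on the universal machine is bounded by a fixed polynomial in $|M|+k$. We can therefore compute from $M$ an integer $k_0\ge2$ such that, for all $k\ge k_0$, everything fits and the tableaux of level $k$ do compute the functions $f_{k+1,i}$.

\begin{theo}[Simulation theorem]\label{thm:simulation}
Let $k\ge k_0$ be such that $M$ does not halt within $k$ steps. Consider a correct interval of a $g_k$-diagram during one period.
\begin{enumerate}
\item The bonds between different pairs are idle.
\item In each pair contained in the interval, the contents at the two checkpoints agree outside the registers.
\item The two registers of such a pair are transformed by $g_{k+1}$ if both blocks are clean, and are unchanged otherwise.
\end{enumerate}
\end{theo}

\begin{proof}
Item (1) is part of the definition of the schedule. Suppose that the clock increases. Every guarded update restores all the bits except its target, so the condition $W=0$ holds for all the updates or for none. The computing slots thus apply $g_{k+1}$ to the registers if both blocks are clean, and have no effect otherwise. By Lemma~\ref{lem:reversal} the remaining slots reverse each block. This matches the change of reading direction at the next checkpoint, and proves (2) and (3).

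If the clock decreases, the same involutions are applied in the opposite order. The contents then undergo the inverse of the map just described, and this map is an involution.
\end{proof}

In particular, every $g_{k+1}$-diagram $x'$ on $\Z$ of parity $0$ has an \emph{encoding}, which is the $g_k$-diagram on $\Z$ of parity $0$ with the following state at time $0$. Wire $i$ has clock $0$ and address $i \bmod 2Q$, the block $[jQ,(j+1)Q)$ has register $(x')^0_j$, and all other payload bits are zero. The register of this block at time $mT$ is then $(x')_j^m$, for every $m\in\Z$.

\subsection{The two behaviours}
The idea in the halting case is the following. A long interval contains an incorrect bond, contains a block which is not clean, or simulates a long interval of the next level. The first two are permanent walls, and the third case is handled by induction.

\begin{prop}\label{prop:screen}
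If $M$ halts, then some integer screens $g_{k_0}$ from both sides.
\end{prop}

\begin{proof}
For large $k$ the gate $g_k$ is the identity, which is screened by $1$. It is enough to prove, for $k$ as in Theorem~\ref{thm:simulation}, that if $R'$ screens $g_{k+1}$ from the right, then $R=(R'+4)Q+T+2$ screens $g_k$ from the right. The argument for the left is symmetric.

Let $x,y$ be $g_k$-diagrams on $[0,R]$ and let $t$ be as in the definition of screening. We only compare them at times between $0$ and $t+1$. In this range, wire $0$ receives the same value in both diagrams whenever its bond is inactive. This gives the following property.
\begin{itemize}
\item[$(*)$] Let $1\le b<R$. If $x$ and $y$ agree on $[0,b]$ at some time, they keep agreeing on $[0,b]$ as long as the bond $(b,b+1)$ is idle in both.
\end{itemize}
By Lemma~\ref{lem:control}, the addresses and clocks on $[1,R-1]$ are the same in $x$ and $y$ at all times. If a bond of this interval is incorrect, it is always idle, and $(*)$ finishes the proof. So assume that $[1,R-1]$ is correct.

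Let $t_0\in[0,T)$ be the first checkpoint. Discrepancies move by at most one wire per step, so $x$ and $y$ agree on $[0,R-T]$ up to time $\min(t_0,t+1)$. We may thus assume $t_0\le t$. Choose consecutive blocks $B_{-1},B_0,\dots,B_{R'+1}$ inside $[2,R-T]$. By Theorem~\ref{thm:simulation}(2), the contents of $B_0,\dots,B_{R'}$ outside the registers are constant, and are the same in both diagrams. If all these blocks are clean, put $B=B_0$. Otherwise let $B$ be the left neighbour of one of them which is not clean. Let $J$ be the interval from wire $0$ to the right end of $B$.

We show by induction that $x$ and $y$ agree on $J$ at the successive checkpoints, and on $J\setminus B$ in between. Suppose that they agree on $J$ at the start of a period. If $B$ is paired with its left neighbour, the bond at the right end of $J$ is idle and $(*)$ applies to $J$.

If $B$ is paired with its right neighbour, then $(*)$ applies to $J\setminus B$, and it remains to compare the contents of $B$ at the end of the period. When the right neighbour is not clean, the content of $B$ does not change. In the other case $B=B_0$, and the registers of $B_0,\dots,B_{R'}$ at the checkpoints form two $g_{k+1}$-diagrams on $[0,R']$. They have the same parity, they are equal at $t_0$, and they have agreed so far on their wire $0$, whose bond is now active. Since $R'$ screens $g_{k+1}$, the new registers of $B$ agree.

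This completes the induction. As wire $0$ belongs to $J\setminus B$, we get $x_0^{t+1}=y_0^{t+1}$.
\end{proof}

In the other case we find a discrepancy that travels a long way and comes back. For $K>k_0$ put
\[
\Theta_K=\prod_{k_0\le k<K}T_k,\qquad
\theta_K=\prod_{k_0\le k<K}\frac{Q_k}{T_k}=\prod_{k_0\le k<K}(1-2^{-k})\in[1/2,1].
\]
Distances in the plane are measured in the supremum norm.

\begin{prop}\label{prop:wedge}
Suppose that $M$ does not halt. Let $K>k_0$ and $\eta\in\{-1,1\}$. There are two $g_{k_0}$-diagrams on $\Z$ of parity $0$ whose set of discrepancies has a translate $D$ with the following properties.
\begin{enumerate}
\item Some point of $D$ is within distance $5\Theta_K$ of the origin.
\item Every $(i,t)\in D$ with $|t|\le (Q_K/2-4)\Theta_K$ is within distance $5\Theta_K$ of the wedge $\{i=\eta\,\theta_K|t|\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Take any $g_K$-diagram on $\Z$ which is an encoding. Change one payload at time $t_*=T_K-Q_K/2$, on wire $0$ if $\eta=1$ and on wire $Q_K-1$ if $\eta=-1$. The new row determines a second diagram. For $|t-t_*|\le Q_K/2$ the schedule only swaps payloads inside the blocks. By Lemma~\ref{lem:reversal}, at each of these times the two diagrams differ on exactly one wire. Its displacement from the chosen wire is $\eta|t-t_*|$, up to an error of at most $1$.

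Encode both diagrams repeatedly down to level $k_0$, and let $D_k$ be the set of discrepancies at level $k$. A discrepancy at $(j,m)$ on level $k+1$ gives one in the $j$-th block at time $mT_k$. Conversely, a pair of blocks evolves on its own during a period, so it contains a discrepancy only if one of its registers does at the start of the period. Hence the Hausdorff distance between $D_k$ and $\{(Q_kj,T_km):(j,m)\in D_{k+1}\}$ is at most $2T_k$. Adding these errors over all levels, $D_{k_0}$ is within Hausdorff distance $2\sum_{k_0<k\le K}\Theta_k\le4\Theta_K$ of
\[
\{(\theta_K\Theta_Kj,\ \Theta_Km):(j,m)\in D_K\}.
\]
It remains to translate the image of the changed site to the origin.
\end{proof}

\section{Nonexpansive half-planes of shift automorphisms}\label{sec:expansivity}

We transfer the gate $g=g_{k_0}$ over $A=A_{k_0}$ to the given shift by the marker method \cite{BLR}.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
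We may assume that $X$ is the edge shift of a strongly connected graph which is not a cycle. Choose two different first-return loops $\alpha,\beta$ at some vertex. A \emph{marker} is a path $\alpha^3\beta w\beta$, where $w$ is a concatenation of $2n_{k_0}$ factors from $\{\alpha\beta,\beta\alpha\}$. The markers have a common length $\ell\ge5$ and are in bijection with $A\times A$. We view each one as holding two wires.

An occurrence of a marker in a point of $X$ is a union of consecutive first-return loops. As a word in $\alpha,\beta$, a marker begins with $\alpha^3$, ends with $\beta$ and contains $\alpha^3$ only once. So different occurrences never overlap. It follows that replacing markers by markers gives a point of $X$ whose markers occur at the same positions.

Let $E$ apply $g$ to the two wires of each marker. Let $O$ apply $g$ to the two facing wires of any two markers that are immediately adjacent. These are automorphisms of $X$ with $E^2=O^2=\mathrm{id}$, and their block codes are computable from $M$. Put $\phi_M=O\circ E$. Under the alternate action of $E$ and $O$, every maximal run of adjacent markers traces a $g$-diagram. Its end wires, if any, keep their values when their bonds are inactive.

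\medskip
Suppose that $M$ halts, and let $R$ be given by Proposition~\ref{prop:screen}. Let $x,y\in X$ agree on $[-\ell(R+4),\ell(R+4)]$. We claim that $(\phi_M^mx)_0=(\phi_M^my)_0$ for all $m\ge0$. This is clear if the origin is not in a marker. Otherwise take a wire of that marker and suppose that its values differ at some first time. This discrepancy comes through its left or its right bond. If the run extends for at least $R$ wires on that side, this contradicts screening. If not, the run ends at the same place in $x$ and $y$. The wires on that side then start from the same values and have so far received the same inputs, which is again a contradiction.

Thus all positive powers of $\phi_M$ are block codes of one fixed radius. There are finitely many of these, so $\phi_M$ has finite order.

\medskip
Suppose that $M$ does not halt. The two diagrams of Proposition~\ref{prop:wedge} with $\eta=-1$ give two bi-infinite concatenations of markers $x_K,y_K\in X$. Wire $i$ at time $t$ corresponds to the site $(\ell i/2,t/2)$, and under this correspondence the discrepancies of the diagrams are within bounded Hausdorff distance of $\Delta(x_K,y_K)$. Recall that $\ell\theta_K\ge2$. So, after moving the pair by the action, we have $(0,0)\in\Delta(x_K,y_K)$ and
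\[
n\le-2|m|+C\Theta_K\quad\text{for all }(n,m)\in\Delta(x_K,y_K)\text{ with }|m|\le Q_K\Theta_K/8,
\]
where $C$ does not depend on $K$.

Fix $\lambda\in[-1,1]$, and let $(n_K,m_K)$ maximize $n+\lambda m$ over this part of $\Delta(x_K,y_K)$. Then
\[
0\le n_K+\lambda m_K\le-|m_K|+C\Theta_K,
\]
so $|m_K|\le C\Theta_K$. Move the pair once more so that this site becomes the origin. The new pair differs at $(0,0)$, and it agrees at every $(n,m)$ with $n+\lambda m>0$ and $|m|\le(Q_K/8-C)\Theta_K$. The last bound tends to infinity with $K$. Any accumulation point is therefore a pair of different points with no discrepancy in the half-plane $\{n+\lambda m>0\}$. So the unit vector in the direction $-(1,\lambda)$ belongs to $\ND(\phi_M)$. The choice $\eta=1$ gives the opposite vectors in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $F_M=\sigma\circ\phi_M$. If $M$ halts, then $F_M^p=\sigma^p$ for some $p\ge1$, so $F_M$ is expansive. If $M$ does not halt, then $(1,-1)/\sqrt2\in\ND(\phi_M)$, so $F_M$ is not expansive. An algorithm for expansivity would thus solve the halting problem.
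\end{proof}

By compactness, an automorphism $F$ is expansive if and only if, for some $N$, the words $(F^mx)_{[-N,N]}$ with $|m|\le N$ determine $x_{[-N-1,N+1]}$. This condition can be checked for each $N$. We obtain the exact complexity of the problem.

\begin{cor}
The expansive automorphisms of an infinite irreducible shift of finite type form a $\Sigma^0_1$-complete set. The least $N$ as above is not bounded by any computable function of the radii of $F$ and $F^{-1}$.
\end{cor}

The vectors $(0,\pm1)$ never belong to $\ND(\phi)$, since $\sigma$ is expansive. The next corollary says that the smallest possible set cannot be told apart from one that contains nearly all the other vectors.

\begin{cor}
Let $X$ be an infinite irreducible shift of finite type and let $0<\delta<1$. No algorithm distinguishes the automorphisms $\phi$ of $X$ with $\ND(\phi)=\{(\pm1,0)\}$ from those for which $\ND(\phi)$ contains every unit vector with $|v_1|\ge\delta$.
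\end{cor}

\begin{proof}
Take $\phi=\phi_M^q$ with $q\ge1/\delta$. If $M$ halts, each set $\Delta(x,y)$ is invariant under a nonzero vertical translation. Hence $\ND(\phi)\subseteq\{(\pm1,0)\}$, with equality by Schwartzman's theorem. If $M$ does not halt, restrict the pairs of Theorem~\ref{thm:gap} to the times in $q\Z$. This shows that $\ND(\phi)$ contains all unit vectors with $|v_2|\le q|v_1|$.
\end{proof}

Our walls are defects that never move. In a positively expansive cellular automaton every discrepancy spreads in both directions, and our method does not answer the noninvertible version of the problem.

\begin{ques}
Is it decidable whether an endomorphism of a full shift is positively expansive?
\end{ques}

\section{Finiteness in one-sided dynamics}\label{sec:onesided}

Call a gate \emph{one-way} if the new state of its right wire depends only on the old state of that wire. The only part of Section~\ref{sec:simulation} that really needs information to move to the right is the reversal of the blocks, which served to keep the speed. We now remove it.

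\begin{prop}\label{prop:oneway}
From a Turing machine $M$ one can compute a one-way gate $g$ with the following properties. If $M$ halts, some integer screens $g$ from the right. If $M$ does not halt, the $g$-diagrams on $\Z$ of parity $0$ have no common period in time.
\end{prop}

\begin{proof}
We repeat the construction of Section~\ref{sec:simulation} with three changes.
\begin{enumerate}
\item[(a)] We take $Q_k=2^{3k}$ and keep $T_k=2^{6k}$. Contents are always read from left to right. There are no swaps, and all $T_k$ slots are available for computing.
\item[(b)] Schedules use only left additions, so their gates are one-way. In \eqref{eq:updates} we keep only the first of the three rounds on the payloads, followed by the updates of the clocks. With our order of the bits, each $f_{k,i}$ now depends only on the bits to the right of its target. In the input of its tableau, we replace all the other bits of $\xi$ by $0$.
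\item[(c)] In a guarded update, $W$ consists only of the tableau bits of the pair that lie to the right of the target, listed from right to left.
\end{enumerate}

We check that every instruction has its sources to the right of its target. The first row of a tableau reads register bits of later segments. Each other row reads the previous row, which is stored on its right. A helper $d_i$ reads $w_i$ and $d_{i-1}$, the flag reads the leftmost helper of $W$, and the register bit reads its flag and its answer. By Lemma~\ref{lem:routing}, the schedule indeed consists of left additions.

The layout needs $O(k4^k)$ positions, fewer than $Q_k$ for large $k$. Each of the $O(k^24^k)$ instructions now takes $O(Q_k)$ slots. The total is $O(k^232^k)$, which is less than $T_k$ for large $k$. So $e$ and $k_0$ can be chosen as before, and we put $g=g_{k_0}$.

Theorem~\ref{thm:simulation} holds with the same proof, except that item (3) becomes the following. The registers are transformed by $g_{k+1}$ if both blocks are clean, and the left register is unchanged if the right block is not clean. This is all that was used to define encodings and to prove screening from the right in Proposition~\ref{prop:screen}. The first property follows.

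Suppose that $M$ does not halt and that all $g$-diagrams on $\Z$ of parity $0$ have period $p$. If an encoding has period $p$, it has period $pT_k$, so the encoded diagram has period $p$. By induction, all $g_K$-diagrams on $\Z$ of parity $0$ have period $p$, for every $K\ge k_0$. But their clocks have least period $2T_K$, which exceeds $p$ for large $K$.
\end{proof}

Recall that an invertible Mealy automaton over a finite alphabet $B$ has finitely many states. A state reads a letter, outputs the image of this letter under a permutation attached to the state, and passes to a new state. Each state thus defines a bijection of the set of infinite words over $B$. The \emph{group of the automaton} is the group generated by these bijections.

\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
Let $g$ be the gate of Proposition~\ref{prop:oneway}, let $A$ be its alphabet, and put $B=A\times A$. Apply $g$ inside each letter of a sequence over $B$, and then between adjacent letters. Since $g$ is one-way, each of these two operations is an involutive block code whose value at $i$ depends only on the letters at $i$ and $i+1$. Their composition therefore defines an automorphism $\phi$ of $B^\N$. It has the form
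\[
(\phi x)_i=\pi_{x_{i+1}}(x_i).
\]
Each $\pi_q$, $q\in B$, is a permutation of $B$. Indeed, a one-way gate permutes the states of its right wire, and it permutes those of its left wire once the right one is given.

If $M$ does not halt, $\phi$ has infinite order by Proposition~\ref{prop:oneway}. Suppose that $M$ halts, and let $R$ screen $g$ from the right. The first discrepancy at a wire cannot come from the left either, because $g$ is one-way. So the whole future of a letter is determined by the initial values of this letter and of the $R$ letters on its right, \emph{whatever is fed in further to the right}. In particular the positive powers of $\phi$ have bounded radius, and $\phi$ has finite order. This proves the first statement.

For the second one we use the reset automaton of \cite{DO}. Its states are the letters $q\in B$. On reading $b$, the state $q$ outputs $\pi_q(b)$ and passes to the state $b$. It defines the bijection
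\[
\hat q(b_1b_2b_3\cdots)=\pi_q(b_1)\,\pi_{b_1}(b_2)\,\pi_{b_2}(b_3)\cdots.
\]
If the word is written from right to left, then $\hat q$ applies the local rule of $\phi$, with $q$ supplied as the right neighbour of $b_1$.

Suppose that the group is finite. Then $\hat q^{\,p}=\mathrm{id}$ for some $q\in B$ and $p\ge1$. Beyond position $p$ this map is given by the local rule of $\phi^p$. Hence $\phi^p=\mathrm{id}$, and $M$ halts.

Conversely, suppose that $M$ halts, and consider a product $\hat q_1\cdots\hat q_t$. By the property emphasized above, its output beyond position $R$ does not depend on $q_1,\dots,q_t$, and is given by the local rule of $\phi^t$. Its first $R$ output letters depend only on its first $R$ input letters. The product is thus determined by a permutation of $B^R$ and by the class of $t$ modulo the order of $\phi$. So the maps $\hat q$ generate a finite semigroup of bijections, which is a finite group.

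The group of the automaton is therefore finite if and only if $M$ halts.
\end{proof}

\end{document}
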